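\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\TT{{\mathbb T}} \def\HH{{\mathbb H}}
\def\cF{{\cal F}} \def\cG{{\cal G}} \def\cI{{\cal I}} \def\cL{{\cal L}} \def\cT{{\cal T}}
\def\De{\Delta} \def\Ga{\Gamma} \def\eps{\varepsilon} \def\mt{\widetilde M}

\title{Anomalous partially hyperbolic diffeomorphisms: a classification of the dynamically coherent models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which self orbit equivalences of an Anosov flow on a closed $3$-manifold are leaf conjugate to a dynamically coherent partially hyperbolic diffeomorphism. Up to finite lifts and iterates, they are those which fix every closed orbit that can be homotoped off some family of tori. Equivalently, they make periods grow subexponentially, and the growth is then at most linear. The diffeomorphism can be taken absolutely partially hyperbolic and robustly dynamically coherent, and stably ergodic if the flow is transitive. This gives anomalous examples which are both transitive and dynamically coherent, some of them homotopic to the identity.

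\medskip\noindent\textbf{Keywords:} Partially hyperbolic diffeomorphisms, dynamical coherence, Anosov flows, classification.
\end{abstract}

\section{Introduction}

On a $3$-manifold with large fundamental group, the basic partially hyperbolic diffeomorphism is the time-one map of an Anosov flow. Bonatti, Parwani and Potrie \cite{BPP} found that such a map can sometimes be composed with a Dehn twist without losing either partial hyperbolicity or the center foliation.

Their example raised two problems: to list the partially hyperbolic diffeomorphisms, and to say which of them have a center foliation. The first is now largely solved, in terms of the symmetries of Anosov flows. This paper is about the second. We find exactly which symmetries can occur in the presence of a center foliation.

\subsection{Preliminaries}

Let $M$ be a closed connected $3$-manifold. A diffeomorphism $f$ is \emph{partially hyperbolic} if it preserves a splitting $TM=E^{ss}_f\oplus E^c_f\oplus E^{uu}_f$ into line bundles such that, for some $m>0$ and at every point,
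$$\|Df^m|_{E^{ss}_f}\|<\min\{1,\|Df^m|_{E^c_f}\|\}\le\max\{1,\|Df^m|_{E^c_f}\|\}<\|Df^m|_{E^{uu}_f}\|.$$
It is \emph{absolutely} partially hyperbolic if the three rates are separated by constants. It is \emph{dynamically coherent} if it preserves foliations $W^{cs}_f$ and $W^{cu}_f$ tangent to $E^{ss}_f\oplus E^c_f$ and $E^c_f\oplus E^{uu}_f$. Their intersection is the \emph{center foliation}. For plaque expansivity see \cite{HPS}.

Let $X$ be a smooth Anosov vector field on $M$, with flow $X_t$. We write $\ell(\gamma)$ for the period of a closed orbit $\gamma$. A \emph{self orbit equivalence} is a homeomorphism $\beta$ of $M$ taking oriented orbits to oriented orbits. Two of them are \emph{equivalent} if they have lifts which permute the orbits of the universal cover in the same way. A dynamically coherent $f$ is \emph{leaf conjugate} to $\beta$ if a homeomorphism $k$ takes orbits to center leaves and $f(k(o))=k(\beta(o))$ for each orbit $o$.

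The classical models are Anosov automorphisms of $\TT^3$, skew products, and time-one maps of Anosov flows. Pujals conjectured that they account for all transitive examples, up to finite lifts and iterates \cite{BW}. Rodriguez Hertz, Rodriguez Hertz and Ures conjectured the same for dynamically coherent ones (see \cite{CHHU}). The second conjecture was disproved in \cite{BPP}, and Bonatti and Zhang \cite{BZ} extended the construction to all non-transitive Anosov flows. The first was disproved in \cite{BGP}. Many more examples appear in \cite{BGHP}, where the authors ask which of them are dynamically coherent.

Barthelm\'e, Fenley and Potrie \cite{BFP} attached a self orbit equivalence to each of these examples, through the notion of collapsed Anosov flow. Fenley and Potrie \cite{FP} did so for every transitive example when $\pi_1(M)$ has exponential growth. In the other direction, every self orbit equivalence of a flow with orientable weak foliations comes from a partially hyperbolic diffeomorphism, by work of Bowden and Massoni and its appendix \cite{BoM}.

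Less is known about coherence. It fails on Seifert manifolds when the map induced on the base has a pseudo-Anosov component \cite{BGHP,BFFP1}. On hyperbolic manifolds it forces an iterate to fix every center leaf \cite{BFFP2}. For transitive flows, it is pointed out in \cite{BFP} that the known coherent examples all have a periodic self orbit equivalence.

\subsection{Statements of results}

\begin{defi}
A self orbit equivalence $\beta$ of an Anosov flow on an orientable manifold $M$ is a \emph{multitwist} if there is a finite, possibly empty, family $\cT$ of disjoint embedded incompressible tori such that $\beta(\gamma)=\gamma$ for every closed orbit $\gamma$ freely homotopic into $M\setminus\cT$. A self orbit equivalence is a \emph{virtual multitwist} if some positive iterate lifts to a multitwist on a finite orientable cover.
\end{defi}

The examples of \cite{BPP,BZ} correspond to multitwists along transverse tori. See \cite{BM,BP} for other Dehn twists represented by self orbit equivalences. Note that our definition is about closed orbits and not about the mapping class.

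\begin{theo}\label{t.main}
Let $\beta$ be a self orbit equivalence of a smooth Anosov flow $X$ on a closed $3$-manifold. The following are equivalent.
\begin{enumerate}
\item Some dynamically coherent partially hyperbolic diffeomorphism is leaf conjugate to $\beta$.
\item There is a smooth diffeomorphism $f$, homotopic to $\beta$, such that every diffeomorphism $C^1$-close to $f$ is absolutely partially hyperbolic, dynamically coherent, plaque expansive and leaf conjugate to $\beta$, and has a uniquely integrable center bundle.
\item For every closed orbit $\gamma$, one has $\frac1n\log\ell(\beta^n\gamma)\to0$ as $n\to+\infty$.
\item There is $C$ such that $\ell(\beta^n\gamma)\le Cn\,\ell(\gamma)$ for all closed orbits $\gamma$ and all $n\ge1$.
\item $\beta$ is a virtual multitwist.
\end{enumerate}
If these hold and $X$ is transitive, then $f$ in (2) can be chosen volume preserving and stably ergodic.
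\end{theo}

No orientability is assumed. When $M$ has no hyperbolic piece, condition (5) can be read from the mapping class: it says that there is no pseudo-Anosov component (Remark~\ref{r.graph}).

The first consequence is that the conjectures above remain false when their hypotheses are combined, and even within the homotopy class of the identity.

\begin{coro}\label{c.examples}
There are stably ergodic, robustly dynamically coherent, absolutely partially hyperbolic diffeomorphisms $f$ such that no finite lift of an iterate of $f$ is leaf conjugate to a classical model. They exist
\begin{itemize}
\item on the unit tangent bundle of every closed orientable hyperbolic surface, with $f^n$ not isotopic to the identity for any $n\ne0$;
\item on some graph manifolds, with $f$ homotopic to the identity.
\end{itemize}
\end{coro}

The second is a corrected form of the combined conjecture. Its first half uses the preprint \cite{FP}, on which nothing else here depends.

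\begin{coro}\label{c.classification}
A transitive, dynamically coherent partially hyperbolic diffeomorphism of a closed $3$-manifold with non virtually solvable fundamental group is leaf conjugate to a virtual multitwist of a transitive Anosov flow. Every such virtual multitwist occurs.
\end{coro}

Theorem~\ref{t.main} classifies leaf conjugacy classes. We do not decide whether \emph{every} collapsed Anosov flow associated with a multitwist is coherent. We prove this for the maps $X_N\circ G\circ X_N$ of \cite{BGHP} when $N$ is large (Theorem~\ref{t.coherent}).

\subsection{Organization of the paper}

Section~\ref{s.informal} describes the mechanism, and Section~\ref{s.marks} collects background. Sections~\ref{s.walls} and~\ref{s.stretch} measure how a multitwist stretches orbits. Sections~\ref{s.transverse} and~\ref{s.volume} build the diffeomorphisms, and Section~\ref{s.coherence} proves that they are coherent. The obstruction is found in Sections~\ref{s.necessity} and~\ref{s.dichotomy}. Section~\ref{s.end} assembles the proofs.

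\section{Informal presentation of the proof}\label{s.informal}

Two nearby orbits in a weak unstable leaf travel together for a while and then separate. Call the place where they separate a \emph{mark}. A self orbit equivalence carries marks to marks. A partially hyperbolic diffeomorphism modelled on it also pushes points forward along the orbits, so each point chases the marks ahead of it. Unstable expansion says that it catches every one of them, unless the two center curves have merged. Coherence is thus decided by a race.

If $\beta$ stretches orbits exponentially, distant marks escape at any speed of the point, and center curves must merge. A multitwist creates length only where an orbit crosses a torus, and by a bounded amount at each step. A fast point passes these places one after the other and wins the race. The topology of $3$-manifolds leaves no third possibility.

\section{Anosov flows, lozenges and marks}\label{s.marks}

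We write $E^{ss},E^{uu},E^{cs},E^{cu}$ and $W^{ss},W^{uu},W^{cs},W^{cu}$ for the strong and weak bundles and foliations of $X$. We use a continuous metric making the splitting orthogonal, with $\|X\|=1$. It is chosen so that, for $t\ge0$, $X_t$ multiplies lengths in $E^{uu}$, and $X_{-t}$ lengths in $E^{ss}$, by a factor between $e^{\lambda t}$ and $e^{\Lambda t}$, where $0<\lambda\le\Lambda$.

We mostly work in the universal cover $\mt$ and keep the same letters for lifts. There we write $x+t$ for $X_t(x)$, and we order and subtract points of one orbit accordingly.

We use shadowing, expansivity and the closing lemma freely. The weak bundles are $C^1$, and the weak stable leaves of closed orbits are dense in $M$ \cite{FiH}. The flow on $\mt$ is a trivial line bundle over a plane \cite{Ba1,Fe1}. Hence two points of one orbit at bounded (or small) distance differ by a bounded (or small) time. In $\mt$, a transversal to a weak foliation meets each leaf at most once, and a stable and an unstable leaf share at most one orbit. The stabilizer in $\pi_1(M)$ of an orbit is cyclic, and a nontrivial element fixes at most one orbit in each weak leaf.

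A \emph{lozenge} with corners $a,b$ is an open product region of the orbit plane, bounded by a stable and an unstable half-leaf of each of $a$ and $b$. Every unstable leaf meeting it crosses both stable sides. Each of the four quadrants at an orbit contains at most one lozenge with that corner. Suppose that both weak foliations are coorientable and that $X$ is not orbit equivalent to a suspension. Then the following facts hold \cite{Fe2,Fe3,Ba2,BaF}.
\begin{itemize}
\item[(L1)] If $g\ne1$ in $\pi_1(M)$ fixes an orbit, its fixed orbits are the vertices of a locally finite tree $\cG(g)$. The edges are the lozenges having these orbits as corners, and they are pairwise disjoint. An element and its nontrivial powers fix the same orbits.
\item[(L2)] Only finitely many closed orbits of $M$ lift to the common corner of two lozenges sharing a side.
\item[(L3)] Every subgroup isomorphic to $\ZZ^2$ has nontrivial elements fixing an orbit, and they lie in at most two cyclic subgroups.
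\end{itemize}
If $g$ fixes an orbit and $\langle g,\tau\rangle\simeq\ZZ^2$, then $\tau$ has no periodic vertex in $\cG(g)$, so it translates along an axis.

An \emph{interval} is a compact nontrivial interval $J$ of orbits in a weak unstable leaf of $\mt$. For $x$ in that leaf, let $|J|_x$ be the length of the arc of $W^{uu}(x)$ crossed by $J$. For an orbit $o\in J$, the \emph{mark} $m(J,o)$ is the unique $x\in o$ with $|J|_x=1$. (Pairs of orbits serve as coordinates on $\mt$ in a similar way in \cite{BFM}.)

\begin{lemm}\label{l.marks}
For each self orbit equivalence $\beta$ there is $C_0$ such that
\begin{enumerate}
\item $|\beta(m(J,o))-m(\beta J,\beta o)|\le C_0$ for all $J$ and $o\in J$;
\item if $y\in W^{uu}(x)$ is within leafwise distance $1$ of $x$, then $\beta y\in X_e(W^{uu}(\beta x))$ with $|e|\le C_0$; the same holds for $W^{ss}$.
\end{enumerate}
\end{lemm}
\begin{proof}
The quantities to be bounded are continuous functions of a pointed strong arc of length $1$. These arcs form a compact set modulo $\pi_1(M)$.
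\end{proof}

\section{Walls and gates}\label{s.walls}

In this section $M$ is orientable, (L1)--(L3) hold, and $\cT$ is a finite family of disjoint embedded incompressible tori. Their lifts to $\mt$ are the \emph{walls}. They cut $\mt$ into closed \emph{pieces}, arranged as the vertices of a tree. Let $\Ga_P$ be the stabilizer of a piece $P$, and $N_R(P)$ its closed $R$-neighborhood. A \emph{$P$-orbit} is an orbit fixed by a nontrivial element of $\Ga_P$. A closed orbit is freely homotopic into $M\setminus\cT$ exactly when it lifts to a $P$-orbit for some $P$.

The next construction is a variant of Barbot's Birkhoff tori \cite{Ba2}. For each torus choose a wall $W$ above it, and independent elements $g,\tau$ of its stabilizer such that $g$ fixes an orbit. The axis of $\tau$ in $\cG(g)$ is a chain of lozenges $L_i$, $i\in\ZZ$, with corners $a_i,a_{i+1}$. All these corners project to a finite set $Z$ of closed orbits, each freely homotopic into $M\setminus\cT$.

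Let $\cL$ be the set of all lozenges with a corner above $Z$. It is finite modulo $\pi_1(M)$. The two stable sides of $L\in\cL$ cut an interval on each unstable leaf meeting $L$. The marks of these intervals form a band $S_L$, the \emph{gate} of $L$. Let $\cI$ be the family of all these intervals, for all $L\in\cL$. A \emph{gate point} is a mark $m(I,o)$ with $I\in\cI$, counted once for each $I$.

An orbit meets $S_L$ at most once, and $S_L$ is compact modulo the stabilizer of a corner. So the number of gate points on an orbit segment of length $1$ is uniformly bounded.

\begin{lemm}\label{l.walls}
There is $R>0$ with the following properties, where a point is \emph{deep} for a wall if it is at distance greater than $R$ from it.
\begin{enumerate}
\item An orbit segment with deep points on both sides of a wall contains a gate point.
\item No orbit passes through three deep points on alternating sides of a wall.
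\item An orbit segment which has deep points on both sides of no wall lies in some $N_R(P)$.
\end{enumerate}
\end{lemm}
\begin{proof}
Take $W,g,\tau,L_i,a_i$ as above. The boundary lines of $S_{L_i}$ are $g$-invariant and lie in the planes $W^{cs}(a_i)$ and $W^{cs}(a_{i+1})$. Join them to $a_i$ and $a_{i+1}$ by $g$-equivariant homotopies in these planes, and make the choices $\tau$-equivariantly. Concatenation gives a $\langle g,\tau\rangle$-equivariant map $\RR^2\to\mt$, with image in $\bigcup S_{L_i}\cup\bigcup W^{cs}(a_i)$.

Since $\mt$ is contractible, this map is equivariantly homotopic to a parametrization of $W$. Choose $R$ so that the homotopy stays within distance $R$ of $W$, for each of the finitely many tori. By invariance of the mod $2$ intersection number, a path joining deep points on opposite sides meets the image of the map.

An orbit segment can be perturbed off the countably many leaves $W^{cs}(a_i)$, keeping its deep points deep. As $\bigcup S_{L_i}$ is closed, this gives (1). A perturbed orbit lies in at most one $L_i$, and so meets $\bigcup S_{L_i}$ at most once. This gives (2).

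For (3), whenever the segment has a deep point for a wall, select the side containing it. Two selected sides have a piece in common. Otherwise the deep point in the second would also be deep for the first wall, on the unselected side. Each selected side meets the finite subtree of pieces visited by the segment. By Helly's property for trees, some piece $P$ lies in all of them. A point of the segment outside $N_R(P)$ would be deep beyond a wall of $P$, which is impossible.
\end{proof}

\begin{lemm}\label{l.closed}
Let $a$ be an orbit fixed by $g\in\Ga_P\setminus\{1\}$. If $g$ stabilizes no wall of $P$, then $a\subset N_R(P)$. In any case, there is a piece $P'$ such that $a$ is a $P'$-orbit contained in $N_R(P')$.
\end{lemm}
\begin{proof}
Let $W$ be a wall and $B$ its side not containing $P$. If $gW\ne W$, then $g^{\pm1}B$ is disjoint from $B$. A deep point $y\in a\cap B$ would give the alternating points $g^{-1}y,y,gy$, so there is none. This proves the first claim.

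If $gW=W$, deep points on both sides would alternate by periodicity. So Lemma~\ref{l.walls}(3) applies to every segment of $a$. Only finitely many pieces come within $R$ of a given point. Hence the set of pieces $P'$ with $a\subset N_R(P')$ is finite and nonempty. It is $g$-invariant, so a power of $g$ fixes its elements.
\end{proof}

\section{How a multitwist stretches orbits}\label{s.stretch}

Let $\beta$ be a multitwist. A power of a lift to a further finite cover is again a multitwist, so we may assume that the weak foliations are coorientable.

Suppose first that $X$ is orbit equivalent to a suspension. Then $\mathrm{Out}(\pi_1(M))$ is finite and each nontrivial element fixes at most one orbit. So a power of \emph{any} self orbit equivalence fixes all closed orbits. In this case we pass to that power and take $\cT=\emptyset$, with one piece and no gates.

Otherwise we use Section~\ref{s.walls}. Since $\beta$ fixes the orbits in $Z$, its lifts preserve $\cI$.

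For an orbit segment $\sigma=[x,y]$ put $\De(\sigma)=(\beta y-\beta x)-(y-x)$. This quantity is additive under concatenation.

\begin{prop}\label{p.defect}
There is $C_1$ such that $|\De(\sigma)|\le C_1$ for every orbit segment $\sigma$ with no gate point in its interior.
\end{prop}
\begin{proof}
By Lemma~\ref{l.walls} and continuity, it suffices to treat segments contained in some $N_R(P)$. We work in $\mt/\Ga_P$, where $N_R(P)$ has compact image. Every closed orbit of this cover projects to a closed orbit fixed by $\beta$, so $\De$ vanishes on its periods.

Consider two segments of equal duration whose initial points, and whose final points, are joined by strong unstable arcs of length at most $1$. By Lemma~\ref{l.marks}(2), their values of $\De$ differ by at most $2C_0$. The same holds for strong stable arcs. By the closing lemma and local product structure, there is therefore $\eps>0$ such that $\De$ is uniformly bounded on segments whose endpoints are $\eps$-close in $\mt/\Ga_P$.

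Cover the image of $N_R(P)$ by $m$ closed sets of diameter at most $\eps$. Follow $\sigma$ from its initial point to its last visit to one of the sets containing that point. Then follow it for one more unit of time, and repeat. No set is used twice. So $\sigma$ is a union of at most $m$ almost closed segments and $m$ segments of length at most $1$. This bounds $\De(\sigma)$, and there are finitely many pieces modulo $\pi_1(M)$.
\end{proof}

\begin{coro}\label{c.linear}
Every virtual multitwist satisfies condition (4) of Theorem~\ref{t.main}.
\end{coro}
\begin{proof}
One application of $\beta$, or a finite lift, changes periods by a bounded factor. So we may assume that $\beta$ is as above. Let $i(\gamma)\le C\ell(\gamma)$ be the number of gate points in a period of $\gamma$. It counts the intervals of $\cI$ containing a lift of $\gamma$, modulo its stabilizer, so $i(\beta\gamma)=i(\gamma)$. Proposition~\ref{p.defect}, applied to large multiples of $\gamma$, gives $\ell(\beta\gamma)\le\ell(\gamma)+C_1i(\gamma)$. Now iterate.
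\end{proof}

The next statement says that a fast point catches every mark.

\begin{prop}\label{p.race}
Let $\beta$ be a lift of a virtual multitwist. There is $N_0$ with the following property. Let $x_n,y_n\in\mt$, $n\ge0$, be such that, for all $n$,
\begin{itemize}
\item $x_{n+1}$ is on the orbit of $\beta x_n$, and $x_{n+1}-\beta x_n\ge N_0$;
\item $y_{n+1}$ is on the orbit of $\beta y_n$;
\item $y_n\in W^{uu}(x_n)$, within leafwise distance $1$ of $x_n$.
\end{itemize}
Then $x_0=y_0$.
\end{prop}
\begin{proof}
Since $\beta$ preserves the order on orbits, the hypotheses pass to $\beta^j$ and the sequences $x_{jn},y_{jn}$. Changing the lift amounts to moving the points by deck transformations. So we may assume that $\beta$ is a multitwist as above. Choose $N_0$ so that
$$e^{\lambda(N_0-2C_0)}>2\qquad\text{and}\qquad N_0\ge C_1+2C_0+1.$$

Suppose that $x_0\ne y_0$. Take an orbit $o$ strictly between theirs, and let $w_n=\beta^no\cap W^{uu}(x_n)$. By Lemma~\ref{l.marks}(2), $w_{n+1}-\beta w_n\ge N_0-C_0$.

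Let $J$ be the set of orbits $o'\subset W^{cu}(o)$ such that, for all $n\ge0$, $\beta^no'$ meets $W^{uu}(w_n)$ within distance $1$ of $w_n$. It is an interval containing $o$ in its interior, and $|\beta^nJ|_{w_n}\le2$. For an interval $I\ni o$, put
$$D_n(I)=m(\beta^nI,\beta^no)-w_n .$$
By Lemma~\ref{l.marks}(1),
\begin{equation}\label{e.passed}
D_n(I)\le0\ \Longrightarrow\ D_{n+1}(I)\le2C_0-N_0<0 .
\end{equation}
It follows that $D_n(J)>0$ for all $n$, since otherwise $|\beta^{n+1}J|_{w_{n+1}}>2$.

Now let $I\in\cI$ contain $o$. If $I\subset J$, then $D_n(I)\ge D_n(J)$ for all $n$. If $I\not\subset J$, then $D_n(I)<0$ for some $n$, by the definition of $J$, and hence for all later $n$. In this second case $|I|_{w_0}$ is bounded below, because $o$ is interior to $J$. So $D_0(I)$ is bounded above, and only finitely many such $I$ have $D_0(I)>0$. By \eqref{e.passed}, for all large $n$ we have $D_n(I)<0$ simultaneously for all $I\not\subset J$.

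As $\beta$ preserves $\cI$, for large $n$ there is no gate point strictly between $w_n$ and $m(\beta^nJ,\beta^no)$. Proposition~\ref{p.defect} gives
$$D_{n+1}(J)\le D_n(J)+C_1+C_0-(N_0-C_0)\le D_n(J)-1 .$$
This contradicts $D_n(J)>0$.
\end{proof}

\section{Transverse diffeomorphisms and self orbit equivalences}\label{s.transverse}

Following \cite{BGHP}, a diffeomorphism $G$ of $M$ is \emph{transverse} if $DG(E^{uu})$ is transverse to $E^{cs}$ and $DG(E^{cu})$ is transverse to $E^{ss}$. We call $G$ \emph{$\eps$-adapted} if $DG^{-1}(E^{cs})$ and $DG(E^{cu})$ make angles less than $\eps$ with $E^{cs}$ and $E^{cu}$ respectively. If $G$ is transverse, then $X_tGX_t$ is $\eps$-adapted for all large $t$.

Fix $\delta>0$ much smaller than $1$, the expansivity constant of $X$, and the scale of local product structure. Fix $\eps_0$ so small that complete curves making an angle at most $10\eps_0$ with $X$ are $\delta$-shadowed by orbits, and that the maps $p,q$ below are $\delta$-close to the identity. \emph{Adapted} will mean $\eps_0$-adapted.

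For adapted $G$, the foliations $\cF^-=W^{cu}\cap G^{-1}(W^{cs})$ and $\cF^+=G(\cF^-)$ are $C^1$ and almost tangent to $X$. The next lemma is a form of \cite[Theorem A]{BFP} which does not depend on a time parameter.

\begin{lemm}\label{l.betaG}
Let $G$ be $\eps$-adapted, with $\eps\le\eps_0$. There are homeomorphisms $p$ and $q$, $O(\eps)$-close to the identity and depending continuously on $G$, which take the leaves of $\cF^-$ and $\cF^+$ respectively to orbits. The map $\beta_G=qGp^{-1}$ is a self orbit equivalence.
\end{lemm}
\begin{proof}
Let $\psi_t$ be the flow of the field $Y$ tangent to $\cF^-$ with $Y-X\in E^{uu}$. The path $t\mapsto X_{-t}\psi_t(x)$ lies in $W^{uu}(x)$ and has speed $O(\eps e^{-\lambda t})$ for $t\geq 0$. Its limit $p(x)$ depends continuously on $x$ and $G$, and $p\psi_t=X_tp$. Being close to the identity, $p$ is onto. Define $q$ symmetrically from $\cF^+$, moving along $W^{ss}$.

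Suppose that $p(x)=p(y)$ with $x\ne y$. Let $\alpha_0$ be the strong unstable arc from $x$ to $y$. The arcs $\alpha_t=\psi_t(\alpha_0)$ have length $O(\eps)$ for all $t\in\RR$. So the arcs $G(\alpha_t)$ have bounded length, and they are uniformly transverse to $W^{cs}$. They are images of $G(\alpha_0)$ under holonomy of $W^{cs}$ along segments of $\cF^+$ of length comparable to $|t|$. For one sign of $t$, these segments run forward.

Using $q$, such a segment is homotopic in its weak stable leaf to a forward orbit segment of comparable length, together with two short arcs. So the derivative of the holonomy grows exponentially, uniformly on $G(\alpha_0)$. This is a contradiction. Hence $p$ is injective, and symmetrically so is $q$.

Thus $\beta_G$ is a homeomorphism permuting the orbits. If it reversed their orientation, it would take unstable leaves to stable leaves. But $p$ preserves each leaf of $W^{cu}$, $q$ preserves each leaf of $W^{cs}$, and $G(W^{cu})$ is transverse to $W^{cs}$.
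\end{proof}

By expansivity, $C^0$-close self orbit equivalences are equivalent. So for any transverse $G$, the equivalence class of $\beta_{X_tGX_t}$ is independent of the large time $t$. We denote it by $\beta_G$. It is constant along paths of transverse diffeomorphisms.

We now show that every class arises. For orientable foliations, Bowden and Massoni \cite{BoM} obtain transverse diffeomorphisms by smoothing $\beta$ with control on the weak foliations. The idea of such a smoothing is theirs. We give a different construction, which needs no orientability.

\begin{lemm}\label{l.smooth}
For every self orbit equivalence $\beta$ and every $\eps>0$, there is a $C^1$ map $H\colon M\to M$ which is $\eps$-close to $\beta$ and transverse to $W^{cs}$, and such that $DH^{-1}(E^{cs})$ is $\eps$-close to $E^{cs}$.
\end{lemm}
\begin{proof}
Let $\phi$ be an increasing homeomorphism between compact intervals, and let $K>0$. For all small $\zeta$ there is a smooth $\phi_\zeta$ with
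$$|\phi_\zeta-\phi|\le\zeta\qquad\text{and}\qquad\phi_\zeta'\ge K\zeta.$$
Indeed, it suffices to mollify the function $w\mapsto\max_{w'\le w}(\phi(w')+2K\zeta(w-w'))$. This function exceeds $\phi$ by at most $\zeta/2$. Points with $w-w'\le1/4K$ contribute at most that much, and the others contribute nothing when $\zeta$ is small.

Choose finitely many $C^1$ foliated boxes $U_i$ and $V_i$ for $W^{cs}$, with $\beta(\overline{U_i})\subset V_i$. Let $w_i$ be a transverse coordinate near $\overline{U_i}$, and $(u_i,v_i)\in\RR\times\RR^2$ coordinates on $V_i$, such that $u_i\circ\beta=\phi_i\circ w_i$ with $\phi_i$ increasing. Take smooth $\chi_i\colon M\to[0,1]$ supported in $U_i$, such that the sets $\{\chi_i=1\}$ cover $M$. Below, $c$ and $C$ are positive constants which depend on these choices but not on $K$ or $\zeta$.

Start with a smooth map $H_0$ which is $\zeta$-close to $\beta$. Define $H_i=H_{i-1}$ outside $U_i$. On $U_i$ put, in the coordinates of $V_i$,
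$$H_i=(1-\chi_i)H_{i-1}+\chi_i\cdot(\phi_{i,\zeta}\circ w_i,\ \hat v_i),$$
where $\hat v_i$ is a smooth $\zeta$-approximation of $v_i\circ\beta$. Each $H_i$ is $C\zeta$-close to $\beta$.

Call a map $H$ \emph{good} at $x\in\overline{U_j}$ if
$$d(u_j\circ H)_x=\alpha\,dw_j+\theta,\qquad\text{with }\alpha\ge cK\zeta\text{ and }\|\theta\|\le C\zeta.$$
Changing $j$ multiplies $du_j$ and $dw_j$ by factors of the same sign, bounded away from $0$ and $\infty$. So the condition is independent of $j$, up to changing $c$ and $C$. It is preserved by convex combinations, and the term involving $d\chi_i$ has norm at most $C\zeta$. By induction, $H_i$ is good on $\bigcup_{j\le i}\{\chi_j=1\}$. The last map is good everywhere. Take $K$ large and then $\zeta$ small.
\end{proof}

\begin{prop}\label{p.realize}
Every self orbit equivalence $\beta$ is equivalent and homotopic to $\beta_G$ for some smooth adapted diffeomorphism $G$.
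\end{prop}
\begin{proof}
Replace $\beta$ by $x\mapsto\beta x+\int_0^1(\beta(x+t)-\beta x)\,dt$. This equivalent map has a continuous positive derivative along the flow. Embed $M$ in a Euclidean space. By mollifying in flow boxes, find a smooth map $G_0$ which approximates $\beta$, together with its derivative along $X$, to within $\eps_1$. Put
$$\Theta(x,y)=\langle y-G_0(x),X(y)\rangle .$$
There is $r>0$, independent of the small number $\eps_1$, such that $\partial_y\Theta(X)>0>\partial_x\Theta(X)$ whenever $d(y,\beta x)\le r$. The equation $\Theta(x,\cdot)=0$ defines a disc $D_x$ in this ball, uniformly transverse to $X$.

Next choose $\eps\le\eps_1$ very small in terms of $G_0$. Let $H$ be given by Lemma~\ref{l.smooth}, and let $H'$ be given by the same lemma for $\beta^{-1}$ and $W^{cu}$. Let $s$ be a coordinate transverse to $W^{cu}$ near $x$, and $u$ a coordinate transverse to $W^{cs}$ near $\beta x$. Define $G(x)$ to be the solution $y$, within $r$ of $\beta x$, of
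\begin{equation}\label{e.G}
\Theta(x,y)=0,\qquad u(y)=u(H(x)),\qquad s(H'(y))=s(x).
\end{equation}
These equations do not depend on the choice of $s$ and $u$.

The first two equations define an arc in $D_x$, uniformly transverse to $W^{cu}$ and passing $O(\eps_1)$-close to $\beta x$. The function $s\circ H'$ is strictly monotone on this arc and close to $s\circ\beta^{-1}$. So there is exactly one solution, and it tends to $\beta x$ uniformly as $\eps_1\to0$.

The common kernel of $du$ and $d(s\circ H')$ is a line $O(\eps)$-close to $X$, on which $\partial_y\Theta\ne0$. The common kernel of $d(u\circ H)$ and $ds$ is also $O(\eps)$-close to $X$, and on it $\partial_x\Theta\ne0$. Hence both partial differentials of \eqref{e.G} are invertible, and $G$ is a $C^1$ local diffeomorphism. It is homotopic to a homeomorphism, so it is a diffeomorphism.

Finally $DG^{-1}(E^{cs})=DH^{-1}(E^{cs})$ and $DG(E^{cu})=(DH')^{-1}(E^{cu})$. So $G$ is $\eps$-adapted, and this survives a $C^1$-small smoothing. By Lemma~\ref{l.betaG}, $\beta_G$ is $C^0$-close to $\beta$.
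\end{proof}

\section{Preserving volume}\label{s.volume}

\begin{prop}\label{p.volume}
Suppose that $X$ preserves a smooth volume and is mixing. Then every smooth transverse diffeomorphism $G$ is joined, by a path of transverse diffeomorphisms, to a smooth one which preserves this volume.
\end{prop}
\begin{proof}
Write $G_*\mathrm{vol}=\rho\,\mathrm{vol}$ and $\rho_t=\rho\circ X_{-t}$. The maps $X_tG$, $t\ge0$, are transverse, and they send $\mathrm{vol}$ to $\rho_t\mathrm{vol}$. Their images of $E^{uu}$ and $E^{cu}$ converge to $E^{uu}$ and $E^{cu}$. All limits in this proof are uniform, as $t\to+\infty$.

Call a family of diffeomorphisms $K$, indexed by $t$, \emph{mild} if $K\to\mathrm{id}$, $DK$ is bounded, and $DK|_{E^{cu}}$ tends to the inclusion. Compositions of mild families are mild, and $KX_tG$ is transverse for large $t$. So it suffices to take $\rho_t\mathrm{vol}$ to $\mathrm{vol}$ by a mild isotopy.

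Cover $M$ by smooth boxes $B_1,\dots,B_m$, with coordinates $(x,y,z)$ and $0\le x\le1$, in which $\mathrm{vol}=dx\,dy\,dz$ and $\partial_x$ is transverse to $E^{cu}$. We claim that if $w$ is continuous with zero mean and $\xi$ is continuous, then
\begin{equation}\label{e.equi}
\int_0^x\xi\cdot(w\circ X_{-t})\,dx\longrightarrow0 .
\end{equation}
Indeed, the functions $w\circ X_{-t}$, $t\ge0$, are equicontinuous along the leaves of the $C^1$ foliation $W^{cu}$. Thickening the segment by small discs in these leaves, we approximate \eqref{e.equi} by a volume integral against a fixed function. That integral tends to $0$ by mixing. Uniformity follows by compactness.

Take a subordinate partition of unity $\chi_j$, and put $r_j=\chi_j(\rho_t-1)$ and $A_j=\int_0^xr_j\,dx$. Let $v=\partial_y+\kappa\partial_x$ be the field of this form lying in $E^{cu}$. The function $\kappa$ is $C^1$. Everything said about $v$ also applies with $z$ in place of $y$. Integration by parts gives
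$$vA_j=\int_0^x(vr_j+r_j\partial_x\kappa)\,dx .$$
The derivative of $\rho_t$ along $E^{uu}$ tends to $0$, and $X\rho_t=(X\rho)\circ X_{-t}$, where $X\rho$ has zero mean. So \eqref{e.equi} gives $A_j\to0$ and $vA_j\to0$. In particular $\mu_j(y,z)=A_j(1,y,z)$ tends to $0$ in the $C^1$ topology.

Let $\psi(x)$ be a bump function with integral $1$. Then $a_j=A_j-\mu_j\int_0^x\psi$ is compactly supported in $B_j$, and $a_j$ and $va_j$ tend to $0$. Define densities by $\rho^0=\rho_t$ and $\rho^j=\rho^{j-1}-\partial_xa_j$. For large $t$ they are bounded away from $0$ and $\infty$, and have bounded derivatives along $E^{cu}$.

Define $K_j(x,y,z)=(k,y,z)$ by $\int_x^k\rho^j\,dx=a_j(x,y,z)$. This smooth diffeomorphism, supported in $B_j$, takes $\rho^{j-1}\mathrm{vol}$ to $\rho^j\mathrm{vol}$. We have $k-x\to0$, and $\partial_xk=\rho^{j-1}/(\rho^j\circ K_j)$ is bounded. Differentiating along $v$ and integrating by parts,
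$$(\rho^j\circ K_j)\,(vk-\kappa\circ K_j)=va_j-\int_x^k(v\rho^j+\rho^j\partial_x\kappa)\,dx\longrightarrow0 .$$
So $K_j$ is mild, and so is the linear isotopy from the identity to $K_j$.

The last density $\rho^m=1+\sum\psi\mu_j$ tends to $1$ in the $C^1$ topology. Apply Moser's argument to the gradient field with divergence $\rho^m-1$, which is $C^1$-small by the Schauder estimates. It takes $\rho^m\mathrm{vol}$ to $\mathrm{vol}$ by an isotopy $C^1$-close to the identity.
\end{proof}

\section{Dynamical coherence}\label{s.coherence}

Let $G$ be transverse and put $f=X_N\circ G\circ X_N$. By \cite[Section 2]{BGHP}, $f$ is absolutely partially hyperbolic for large $N$, and its bundles converge to those of $X$ as $N\to\infty$.

\begin{theo}\label{t.coherent}
If $\beta_G$ is a virtual multitwist, then for all large $N$ there is a $C^1$-neighborhood of $f$ in which every diffeomorphism has a uniquely integrable center bundle, and is dynamically coherent, plaque expansive, and leaf conjugate to $\beta_G$.
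\end{theo}

After shifting $N$ we may assume that $G$ is adapted. Write $\beta=\beta_G$, and choose lifts with $\beta=qGp^{-1}$. Let $f'$ be $C^1$-close to $f$, the closeness depending on $N$. A \emph{center curve} is a complete curve in $\mt$ tangent to $E^c_{f'}$. It is $\delta$-shadowed by a unique orbit $\pi(c)$.

\begin{lemm}\label{l.shadow}
For large $N$, every center curve satisfies $\pi(f'c)=\beta\pi(c)$. Moreover, there is $C$ independent of $N$ with the following property. If $z\in c$, and if $x\in\pi(c)$ and $x'\in\beta\pi(c)$ are $\delta$-close to $z$ and $f'z$, then both $x'-\beta x$ and $\beta^{-1}x'-x$ are at least $N/2-C$.
\end{lemm}
\begin{proof}
As $N\to\infty$, the plane $DX_N(E^{cu}_f)$ tends to $E^{cu}$. The plane
$$DX_N(E^{cs}_f)=DG^{-1}DX_{-N}(E^{cs}_f)$$
tends to $DG^{-1}(E^{cs})$. So $X_Nc$ is as nearly tangent to $\cF^-$ as we wish. The cone around $E^{cu}$ is forward invariant and the cone around $E^{cs}$ is backward invariant. Hence all the curves $X_tc$, $0\le t\le N$, make an angle at most $10\eps_0$ with $X$. Increasing $t$ in steps of size at most $1$ and using expansivity, we see that all are shadowed by $o=\pi(c)$. Symmetrically, the curves $X_tGX_Nc$, $0\le t\le N$, have a common shadow, which is also that of $f'c$.

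The curve $p(X_Nc)$ is a pseudo-orbit whose error tends to $0$ as $N\to\infty$. It therefore lies very close to an orbit, which is $o$ by expansivity. Thus $qGX_Nc=\beta p(X_Nc)$ lies very close to $\beta o$. So $\beta o$ is the shadow of $GX_Nc$, and hence of $f'c$.

For the estimate, follow $X_tz$ by $\delta$-close points of $o$. These advance by at least $1/2$ in each unit of time. Since $G$ is at bounded distance from $\beta$, applying $G$ agrees with applying $\beta$, up to a bounded time along $\beta o$. The final $X_N$ again advances by at least $N/2-1$. As $\beta$ preserves the order on orbits, both inequalities follow.
\end{proof}

We will use the following fact \cite[Proposition 3.1]{BI}. The local strong stable leaves through an arc tangent to $E^c_{f'}$ form a $C^1$ surface tangent to $E^{cs}_{f'}$, and similarly for strong unstable leaves.

\begin{lemm}\label{l.injective}
If $\pi(c)=\pi(c')$, then $c=c'$.
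\end{lemm}
\begin{proof}
Let $o=\pi(c)$ and $z\in c$. Join $z$ to $c'$ by a short strong unstable arc $[z,z_1]$ of $f'$, followed by a short strong stable arc $[z_1,z_2]$. By Lemma~\ref{l.shadow}, for all $n\ge0$ both $f'^nz$ and $f'^nz_1$ are $O(\delta)$-close to $\beta^no$. Their strong unstable leaf is uniformly transverse to $W^{cs}$ and meets $W^{cs}(\beta^no)$ at most once. So the arc between them has length $O(\delta)$ for all $n\ge0$, which forces $z=z_1$. Backward iteration gives $z=z_2\in c'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.coherent}]
Let $c,c'$ be center curves. Suppose that there are $z_n\in f'^nc$, $n\in\ZZ$, such that $z_n$ is $\delta$-close to $f'^nc'$, and $z_{n+1}$ is $\delta$-close to $f'z_n$ along $f'^{n+1}c$. We claim that $c=c'$.

Put $o=\pi(c)$ and $o'=\pi(c')$, and take $x_n\in\beta^no$ which is $\delta$-close to $z_n$. By local product structure, $o''=W^{cu}(o)\cap W^{cs}(o')$ is an orbit. For every $n$, the orbit $\beta^no''$ meets $W^{uu}(x_n)$ within distance $O(\delta)$ of $x_n$. For large $N$, Lemma~\ref{l.shadow} allows us to apply Proposition~\ref{p.race}. So $o''=o$, that is, $o'\subset W^{cs}(o)$. The same argument for $\beta^{-1}$ and $-X$ gives $o'\subset W^{cu}(o)$. Hence $o=o'$, and the claim follows from Lemma~\ref{l.injective}.

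Taking $z_n=f'^nz$ with $z\in c\cap c'$ shows that $E^c_{f'}$ is uniquely integrable. The full claim is plaque expansivity. A surface tangent to $E^{cs}_{f'}$ is locally the strong stable saturation of a center curve. So through each point there is exactly one germ of such a surface. These germs form an invariant foliation, and the same holds for $E^{cu}_{f'}$.

Finally, send $z$ to the point where the shadow of its center leaf crosses a small disc through $z$ transverse to $X$. This map is continuous, equivariant and close to the identity, so it is onto. By Lemma~\ref{l.injective} it induces a bijection from center leaves to orbits. Averaging it over unit center arcs, as at the start of the proof of Proposition~\ref{p.realize}, makes it strictly increasing on each leaf. The result is a homeomorphism, whose inverse is a leaf conjugacy by Lemma~\ref{l.shadow}.
\end{proof}

\section{Coherence forces slow growth}\label{s.necessity}

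\begin{theo}\label{t.slow}
If a dynamically coherent partially hyperbolic diffeomorphism $f$ is leaf conjugate to $\beta$, then $\frac1n\log\ell(\beta^n\gamma)\to0$ for every closed orbit $\gamma$.
\end{theo}

Let $k$ be the leaf conjugacy.

\begin{lemm}\label{l.identify}
After possibly reversing the flow, $k(W^{cs})=W^{cs}_f$ and $k(W^{cu})=W^{cu}_f$.
\end{lemm}
\begin{proof}
The foliations $k^{-1}(W^{cs}_f)$ and $k^{-1}(W^{cu}_f)$ are topologically transverse and saturated by orbits. On a transversal to a closed orbit, they give two crossing arcs through the fixed point, locally invariant under the return map. A power of this map attracts or repels each of the four branches, so these are the four separatrices. As the arcs cross, the weak stable leaf of the closed orbit lies in a leaf of one of the two foliations.

For each of the two foliations, consider the set of $x$ such that $W^{cs}(x)$ lies in one of its leaves. These two sets are closed and disjoint, and their union is dense. So one of them is $M$. The same applies to $W^{cu}$.
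\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.slow}]
We may replace $\beta$ by $k^{-1}fk$. It permutes the orbits in the same way, and preserves their orientation by Lemma~\ref{l.identify}. After squaring, we may assume that its lift preserves an orientation of $E^{uu}$ on $\mt$.

For $x$ on an orbit $o$, let $J(x)$ be the interval starting at $o$, on the positive side, with $|J(x)|_x=1$. Put $b(x)=m(\beta J(x),\beta o)$. Then $J(bx)=\beta J(x)$, the map $b$ is increasing on orbits, and $|bx-\beta x|\le C_0$. Define
$$A_n=\sup_x\big(b^n(x+1)-b^n(x)\big)<\infty .$$
The map $b$ conjugates orientation preserving deck transformations as $\beta$ does. Applying this to twice a period gives $2\ell(\beta^n\gamma)\le(2\ell(\gamma)+1)A_n$. So it suffices to show that $A_n$ grows subexponentially.

We first claim that there is $C_2$ such that, for every $T>0$, some $n=n(T)\ge1$ satisfies
\begin{equation}\label{e.catch}
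b^n(y+T)\le\beta^ny+C_2\qquad\text{for all }y .
\end{equation}
Take the strong unstable arc of $f$ of length $r$ starting at $k(y)$ on the positive side. It lies in $k(W^{cu}(y))$ and is transverse to the center leaves. So it determines an interval $J_r(y)$ starting at the orbit of $y$. By compactness, $|J_1(y)|_y\ge\theta$ for some $\theta\in(0,1)$, and $|J_r(y)|_y\to0$ uniformly as $r\to0$.

Since $|J(y+T)|_y\ge e^{-\Lambda T}$, we have $J(y+T)\supset J_r(y)$ for some $r=r(T)$. By unstable expansion, $\beta^nJ(y+T)\supset J_1(\beta^ny)$ for some $n=n(T)$. The mark of $\beta^nJ(y+T)$ on the orbit of $\beta^ny$ is $b^n(y+T)$. This proves \eqref{e.catch}, with $C_2=-\lambda^{-1}\log\theta$.

Fix $j$, and put $T=A_j$ and $n=n(T)$. Given $x$, let $y=b^jx$, so that $b^j(x+1)\le y+T$. For $m\ge j+n$, \eqref{e.catch} gives
$$b^m(x+1)-b^m(x)\le b^{m-j-n}(\beta^ny+C_2)-b^{m-j}(y).$$
Telescope the right-hand side through the points $b^{m-j-i}(\beta^iy)$, $0\le i\le n$, using $|b-\beta|\le C_0$. We get
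$$A_m\le C\sum_{i=1}^nA_{m-j-i},$$
with $C$ independent of $j$ and $m$.

Suppose that $\limsup A_m^{1/m}>\nu>1$. Then $A_m/\nu^m$ is unbounded. So there are arbitrarily large $m$ with $A_i\le\nu^{i-m}A_m$ for all $i\le m$. For these, the last inequality gives $1\le C\nu^{-j}/(\nu-1)$. This is false if $j$ was chosen large.
\end{proof}

\section{Slow growth forces a multitwist}\label{s.dichotomy}

\begin{theo}\label{t.dichotomy}
Either $\beta$ is a virtual multitwist, or there are a closed orbit $\gamma$ and $c>0$ with $\ell(\beta^n\gamma)\ge e^{cn}$ for all large $n$.
\end{theo}

Assume that no closed orbit grows exponentially. We may pass to finite covers and iterates. Suspensions were treated in Section~\ref{s.stretch}. So we may assume that $M$ is orientable and (L1)--(L3) hold. We may also assume that each piece of the JSJ decomposition is hyperbolic, or is a circle bundle over an orientable surface of negative Euler characteristic (see \cite{AFW}).

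Up to isotopy, an iterate of $\beta$ preserves each JSJ piece. By Mostow--Prasad rigidity, we may assume that it acts on the group of each hyperbolic piece by an inner automorphism. By the Nielsen--Thurston classification \cite{FM}, we may assume that the base of each Seifert piece is cut by a multicurve into invariant subsurfaces, on which the induced class is trivial or pseudo-Anosov.

Let $\cT$ consist of the JSJ tori and the vertical tori over these multicurves. Each piece $P$ of $\mt$ now has a lift $\beta_P$ of $\beta$ normalizing $\Ga_P$, of one of two types.
\begin{itemize}
\item $P$ is hyperbolic, and $\beta_P$ commutes with $\Ga_P$.
\item $P$ is Seifert, with central fiber $h$ and $\Ga_P/\langle h\rangle=\pi_1(B)$. The lift $\beta_P$ commutes with $h$ and induces on $\pi_1(B)$ the identity or a pseudo-Anosov automorphism.
\end{itemize}
An element of $\Ga_P$ is \emph{peripheral} if it stabilizes a wall of $P$. If $h$ fixes an orbit, then $\pi_1(B)$ acts on $\cG(h)$. This action is free, since stabilizers of orbits are cyclic and $\pi_1(B)$ is torsion free.

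\begin{lemm}\label{l.pA}
The pseudo-Anosov case does not occur.
\end{lemm}
\begin{proof}
Suppose that it does, and take a non-peripheral $g\in\Ga_P$ outside $\langle h\rangle$. By (L3), some nontrivial $g^ih^j$ fixes an orbit $a$.

If $i\ne0$, then all the orbits $\beta_P^na$ lie in $N_R(P)$, by Lemma~\ref{l.closed}. Projecting to $B$, we see that their periods are at least a constant times the lengths of the pseudo-Anosov iterates of the class of $g^i$. These grow exponentially.

If $i=0$, then $\beta_P$ acts on $\cG(h)$. So the pseudo-Anosov automorphism preserves translation lengths for a free action of $\pi_1(B)$ on a simplicial tree. Such an action of a finitely generated group has finitely many conjugacy classes of each length. But the iterates of a non-peripheral class are all distinct.
\end{proof}

The next lemma is close to the estimates of Barthelm\'e and Fenley \cite{BF} on freely homotopic orbits. The bisection argument is a standard one for relatively hyperbolic spaces (compare \cite{Si}).

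\begin{lemm}\label{l.hyperbolic}
Let $P$ be hyperbolic, and let $g\in\Ga_P$ be a nontrivial, non-peripheral element fixing an orbit. Then every vertex of $\cG(g)$ is periodic under $\beta_P$.
\end{lemm}
\begin{proof}
Otherwise, since the tree is locally finite, $\beta_P$ translates along an axis with vertices $a_i$, $i\in\ZZ$. Identify $P$ with the complement $Y$ of an invariant family of disjoint horoballs in $\HH^3$. The family is empty if $M$ is hyperbolic.

We first show that the orbits $\beta_P^na_0$ escape linearly. Two vertices of $\cG(g)$ above the same closed orbit differ by a deck transformation commensurating $\langle g\rangle$. Such an element preserves $P$, the only piece fixed by the powers of $g$, and also the axis of $g$ in $\HH^3$. So finitely many vertices lie above each closed orbit. By (L2), only finitely many vertices are common corners of lozenges sharing a side. This property is preserved by $\beta_P$, so no $a_i$ has it.

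The two lozenges of the axis at $a_i$ therefore lie in opposite quadrants. So do the leaves $W^{cs}(a_{i-1})$ and $W^{cs}(a_{i+1})$, since crossing a leaf of $a_i$ would produce a second fixed orbit of $g$ in that leaf. Hence $W^{cs}(a_i)$ separates them, and no unstable leaf meets both. By local product structure, their distance is bounded below. It follows that
\begin{equation}\label{e.escape}
d(a_0,\beta_P^na_0)\ge cn-C .
\end{equation}

Next we note a property of $Y$. If a geodesic segment of $\HH^3$ with endpoints in $Y$ passes within $D$ of a point $y\in Y$, then it contains a point of $Y$ at bounded distance from $y$ in the path metric of $Y$. Indeed, from depth at most $D$ in a horoball, the segment exits within time $D+\log2$ in the descending direction. Points of $Y$ at bounded hyperbolic distance are at bounded distance in $Y$, by cocompactness.

Combine this with the thinness of triangles, and bisect repeatedly. We find that a path in $Y$ of length $l\ge2$ passes within $Y$-distance $C\log l$ of every point of $Y$ on the geodesic joining its endpoints.

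Let $\ell_n$ be the time by which $g$ translates $\beta_P^na_0$, and fix $y_0\in Y$ on the axis of $g$ in $\HH^3$. By Lemma~\ref{l.closed}, $\beta_P^na_0$ is at uniformly bounded distance from a $g$-invariant path in $Y$, with a fundamental segment of length at most $C\ell_n$. A fixed number of consecutive fundamental segments, suitably placed, form a path whose endpoints project to the axis far from $y_0$ on either side. The geodesic joining these endpoints passes at bounded distance from $y_0$. Hence
$$d(y_0,\beta_P^na_0)\le C\log(\ell_n+2).$$
With \eqref{e.escape}, this shows that $\ell_n$ grows exponentially, contrary to our assumption.
\end{proof}

\begin{lemm}\label{l.periodic}
Every $P$-orbit $a$ is fixed by a lift $\beta'$ of a positive power of $\beta$. Unless $P$ is hyperbolic and $a$ is fixed by a nontrivial peripheral element, $\beta'$ can be chosen to commute with every element of $\Ga_P$ that fixes an orbit.
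\end{lemm}
\begin{proof}
First, $\beta_P$ commutes with every $g\in\Ga_P$ that fixes an orbit. This is clear if $P$ is hyperbolic or $g\in\langle h\rangle$. Otherwise $\beta_Pg\beta_P^{-1}=gh^j$ by Lemma~\ref{l.pA}. Then every $gh^{nj}$ fixes an orbit, and (L3) gives $j=0$.

Let $g\in\Ga_P\setminus\{1\}$ fix $a$. Then $\beta_P$ acts on the locally finite tree $\cG(g)$. The non-peripheral hyperbolic case is Lemma~\ref{l.hyperbolic}.

If $g\in\langle h\rangle$, then $\beta_P$ commutes with the free action of $\pi_1(B)$ on $\cG(h)$. It preserves two distinct axes, so it is not a translation, and a power of it fixes $a$.

In the remaining cases there is $\tau\in\Ga_P$ commuting with $\beta_P$ such that $\langle g,\tau\rangle\simeq\ZZ^2$. Take $\tau=h$ in the Seifert case, and $\tau$ in the stabilizer of the wall in the hyperbolic case. Some $\beta_P^i\tau^j$, with $i>0$, fixes the axis of $\tau$ in $\cG(g)$ pointwise. A power of it fixes $a$.
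\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dichotomy}]
It remains to find one power of $\beta$ that works for all $P$-orbits. Call two orbits \emph{linked} if the weak stable leaf of each meets the weak unstable leaf of the other. Orbits passing close to each other are linked. Distinct linked orbits are not fixed by a common nontrivial element.

We use the following observation, in the spirit of \cite{BG}. Let $a$ and $a'$ be linked. Suppose that $\beta'$ fixes $a$ and commutes with an element $g\ne1$ fixing $a'$. Then $\beta'$ fixes $a'$. Indeed, after possibly inverting $g$, the orbits $g^nW^{cu}(a)\cap g^{-n}W^{cs}(a)$ exist for large $n$ and converge to $a'$. All of them are fixed by $\beta'$.

For each of the finitely many pieces modulo $\pi_1(M)$, cover a compact fundamental set of $N_R(P)$ by finitely many small balls. By Lemma~\ref{l.closed}, it suffices to show that, for each ball, a single power of $\beta$ fixes the projections of all the $P$-orbits meeting it.

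This follows from Lemma~\ref{l.periodic} if there is at most one such orbit. By the same lemma and the observation, it also holds if $P$ is Seifert, or if a non-peripheral $P$-orbit passes near the ball.

Finally, suppose that $P$ is hyperbolic and that two distinct orbits meeting the ball are fixed by peripheral elements $g_1,g_2$, chosen to translate them forward. By the closing lemma, for all large $m,n$ the element $g_1^mg_2^n$ fixes an orbit passing near the ball. The elements $g_1,g_2$ have no common power, so by (L3) they do not commute. They are therefore parabolic with distinct fixed points. Hence $g_1^mg_2^n$ is loxodromic for large $m,n$, and we are in the previous case.
\end{proof}

\begin{rema}\label{r.graph}
The growth assumption was used only in Lemmas~\ref{l.pA} and~\ref{l.hyperbolic}. Suppose that $M$ has no hyperbolic piece. By the proof above and Corollary~\ref{c.linear}, $\beta$ is then a virtual multitwist if and only if, in a cover as above, it has no pseudo-Anosov component on the base of a Seifert piece.
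\end{rema}

\section{Transitive examples and isotopy classes}\label{s.end}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The implications (2)$\Rightarrow$(1) and (4)$\Rightarrow$(3) are immediate. Theorem~\ref{t.slow} gives (1)$\Rightarrow$(3), Theorem~\ref{t.dichotomy} gives (3)$\Rightarrow$(5), and Corollary~\ref{c.linear} gives (5)$\Rightarrow$(4). Proposition~\ref{p.realize} and Theorem~\ref{t.coherent} give (5)$\Rightarrow$(2).

Suppose that $X$ is transitive. By Asaoka's theorem \cite{As}, it is orbit equivalent to a smooth Anosov flow preserving a smooth volume. After conjugating by a diffeomorphism, the orbit equivalence is isotopic to the identity. A smooth time change making two periods incommensurable makes the flow mixing, and it still preserves a smooth volume.

By Proposition~\ref{p.volume}, we can then take $G$, and so $f$, volume preserving without changing the class $\beta_G$. Stable ergodicity is $C^\infty$-dense among volume preserving partially hyperbolic diffeomorphisms with one-dimensional center \cite{HHU}. Since (2) is an open condition, a perturbation of $f$ has all the required properties.
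\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.examples}]
Consider a Dehn twist along an essential simple closed curve in a hyperbolic surface $S$. Its action on triples of points of the circle at infinity defines a self orbit equivalence $\beta$ of the geodesic flow. No nonzero power of $\beta$ is isotopic to the identity, and a closed geodesic crossing the curve has an infinite $\beta$-orbit. By Remark~\ref{r.graph}, $\beta$ is a virtual multitwist.

For the second item, take a contact Anosov flow on a graph manifold which is not Seifert, given by Handel--Thurston surgery \cite{FoH}. It is transitive and skew $\RR$-covered \cite{Ba3}, and we may assume that its weak foliations are coorientable. Such a flow has a self orbit equivalence $\beta$ homotopic to the identity, the one-step-up map, which runs through each free homotopy class of closed orbits \cite{Ba1,Fe1,BG}. Some free homotopy class is infinite, since otherwise the manifold would be Seifert \cite{BF}. So some closed orbit has an infinite $\beta$-orbit. Again $\beta$ is a virtual multitwist, by Remark~\ref{r.graph}.

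In both cases, let $f$ be given by Theorem~\ref{t.main}. It has a center leaf which is not periodic. So no finite lift of an iterate is leaf conjugate to the time-one map of an Anosov flow. The other two models live on manifolds with virtually nilpotent fundamental group.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.classification}]
The second statement follows from Theorem~\ref{t.main}. For the first, we use the following result of Fenley and Potrie \cite{FP}. A transitive partially hyperbolic diffeomorphism $f$ of such a manifold has unique invariant branching foliations, and is a strong collapsed Anosov flow of a transitive Anosov flow. This flow can be taken smooth \cite{Sh}. Thus $f\circ k=k\circ\beta$ for a self orbit equivalence $\beta$ and a map $k$ homotopic to the identity. The map $k$ takes weak leaves, monotonically in the transverse direction, onto leaves of the branching foliations, and it immerses orbits onto center leaves.

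If $f$ is dynamically coherent, the branching foliations are $W^{cs}_f$ and $W^{cu}_f$. Suppose that $k$ sent an interval of weak leaves into a single leaf. By minimality it would send all of $M$ into one leaf, which is impossible for a map homotopic to the identity. So $k$ is locally injective, and hence a homeomorphism. Therefore $f$ is leaf conjugate to $\beta$, which is a virtual multitwist by Theorem~\ref{t.main}.
\end{proof}

\end{document}
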